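# On maximal globally hyperbolic vacuum space-times with rough initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that vacuum initial data $(\gamma,K)\in H^s_{\rm loc}\oplus H^{s-1}_{\rm loc}$ on a three-dimensional manifold have a unique maximal globally hyperbolic development for every real $s>2$. The threshold is $s>(n+1)/2$ in space dimensions $n=4,5$, and $s>n/2+2/3$ for $n\ge6$. Uniqueness holds among all developments whose metric lies locally in the space-time Sobolev space $H^s$. No gauge condition and no Strichartz bound are assumed.

## 1 Introduction

Building on the local theory of [2], Choquet-Bruhat and Geroch [3] showed that smooth vacuum initial data determine a unique maximal globally hyperbolic development. Chruściel [4] extended this to data in $H^s_{\rm loc}\oplus H^{s-1}_{\rm loc}$ for integers $s>n/2+1$, which in three space dimensions means $s\ge3$. In a fixed gauge, however, local solutions exist for all real $s>2$ [12, 22, 24], and it is left open in [4] whether the global theorem survives for such data. We prove that it does. Set
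$$
s_n=\frac{n+1}2\quad(n=3,4,5),\qquad s_n=\frac n2+\frac23\quad(n\ge6).
$$

**Theorem 1.1.** *Let $n\ge3$ and $s_n<s\le\infty$. Let $\Sigma$ be a smooth connected $n$-manifold, with a Riemannian metric $\gamma\in H^s_{\rm loc}$ and a symmetric tensor $K\in H^{s-1}_{\rm loc}$ solving the vacuum constraints. These data have a globally hyperbolic vacuum development $(M,g,i)$ of class $H^s$ with the following properties.*

1. *For every $r>s_n$, every globally hyperbolic vacuum development $(M',g',i')$ of class $H^r$ admits exactly one isometric embedding $\Phi:M'\to M$ with $\Phi\circ i'=i$. It is of class $H^{\min(r,s)+1}_{\rm loc}$.*
2. *$M$ is covered by wave-coordinate charts in which $\partial_t^kg\in C_tH^{s-k}_{\rm loc}$ for $0\le k\le s$, and $\partial g\in L^2_tL^\infty_x$.*

*In particular, $(M,g,i)$ is inextendible among such developments, is unique up to isometry, and does not depend on $s$.*

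"Class $H^r$" means that the metric components are in $H^r_{\rm loc}$ as functions of all $n+1$ coordinates; see Definition 2.1. Such metrics need not be Lipschitz, and no foliation is singled out. The condition is weaker than the slice-by-slice condition of [4], which is recovered in point 2. For $n\le5$ our range of $r$ is exactly the one in which $H^r_{\rm loc}(\mathbb R^{n+1})$ consists of continuous functions. The case $s=\infty$ shows that the classical maximal development cannot be enlarged by admitting such rough metrics, a question discussed in [20].

We do not reach $s=2$ when $n=3$. At that exponent the a priori bounds of [13] are available, but local existence in wave coordinates fails [8].

Three obstacles stand between the earlier proofs and Theorem 1.1.

1. Local uniqueness is usually proved by transforming both solutions to wave coordinates, which on the face of it costs a derivative (compare [12]). Planchon and Rodnianski removed this loss for $s>n/2+1$; see [6, Section 4.3] and [17]. Work on local uniqueness for $2<s<5/2$ is announced in [17], but we are not aware that it has appeared. For our competing metrics, the bound $\partial g\in L^1_tL^\infty_x$ that underlies the energy inequality for $\Box_g$ is not available.
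2. The global argument restarts the evolution on hypersurfaces dictated by the geometry, whereas the norms of the local theory are tied to one foliation.
3. An isometry has to be extended to boundary points of its domain. Sbierski [21] has shown that this can be done for Lipschitz metrics, and that it can fail for Hölder continuous ones.

The main new ingredient is a gauge which removes the first obstacle. The Killing operator has a left inverse $\mathcal R$ which gains a full derivative and whose kernel is supported in a timelike cone. We compare an arbitrary solution $g$ with a Smith–Tataru solution $\bar g$ by imposing $\mathcal R(g-\bar g)=0$. Like an elliptic gauge, this can be achieved without loss of regularity. Like a hyperbolic gauge, it respects domains of dependence. Every vacuum metric of our class then turns out to be locally isometric to a Smith–Tataru solution, and this removes the other two obstacles.

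Left inverses of this kind are known. They go back to Reshetnyak [18]; for conic operators and their use on constraint equations see [11, 15, 16]. We have not seen them used to fix the gauge in the evolution problem. Our use of Strichartz estimates for the difference of two solutions follows [22], and the gluing of all developments along maximal common ones follows [20]. The reduction of the global theorem to a list of local hypotheses is modelled on [4].

## 2 Existence of local developments

We write $d=n+1$ and $z=(t,x)\in\mathbb R^d$. The Minkowski metric is $\eta$, the open Euclidean ball of radius $R$ about $0\in\mathbb R^d$ is $B_R$, and
$$
\Diamond=\{|t|+|x|/2<1\},\qquad L^pL^q=L^p_tL^q_x,\qquad \Lambda=(1-\Delta_x)^{1/2}.
$$
The symbol $\partial$ stands for all space-time derivatives. We set
$$
(LX)_{\mu\nu}=\partial_\mu X_\nu+\partial_\nu X_\mu ,
$$
where the index of a vector is lowered with $\eta$. Constants implied by $\lesssim$ are independent of the small parameter $\epsilon$. Standard facts on Sobolev spaces are listed as B1–B4 in Appendix B.

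A vector $v=(v^0,v')$ is *steep* if $|v'|<|v^0|/2$. A chart is *nearly Minkowskian* if $\partial_t$ is future directed and $g$ is so close to $\eta$ that steep vectors are timelike and causal vectors satisfy $|v'|\le\frac32|v^0|$. Causal curves are locally Lipschitz, with tangent causal and of one time orientation almost everywhere.

**Definition 2.1.** Let $r>d/2$. A *space-time of class $H^r$* is a Hausdorff, second countable $d$-manifold with $H^{r+1}_{\rm loc}$ transition maps, carrying a time-oriented Lorentzian metric with components in $H^r_{\rm loc}$. It is *vacuum* if its Ricci tensor, which lies in $H^{r-2}_{\rm loc}\subset L^2_{\rm loc}$, vanishes.

A *development* of an open set $V\subset\Sigma$ is a vacuum space-time with an embedding $i:V\to M$ such that:

- near each point of $S=i(V)$ there is an *adapted* chart, in which $i(x)=(0,x)$ for some smooth coordinates $x$ on $\Sigma$;
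- the induced metric and extrinsic curvature, defined as traces, are $\gamma$ and $K$;
- each inextendible causal curve meets $S$ exactly once.

By B3, the first condition says that $i$ is of class $H^{r+1/2}_{\rm loc}$.

A *local isometry* is a map preserving metrics and time orientations which is of class $H^{\rho+1}_{\rm loc}$ for some $\rho>d/2$. Between space-times of class $H^r$ it is automatically of class $H^{r+1}_{\rm loc}$ (Lemma B.1). An *isometric embedding* is an injective local isometry.

To *zoom in* at a point is to choose a chart centred there with $g(0)=\eta$, and to replace $g$ by $g(\lambda\,\cdot)$ with $\lambda$ small. Initial data are replaced by $(\gamma(\lambda\,\cdot),\lambda K(\lambda\,\cdot))$. This preserves the vacuum equations. By B4 it makes $\|g-\eta\|_{H^r(B_R)}$ as small as we wish, for any given $R$.

We begin with the rigidity of isometries.

**Proposition 2.2.** *Two local isometries $\psi_1,\psi_2$ from a connected space-time into another one are equal if they agree on a non-empty open set, or on a piece of a spacelike $C^1$ hypersurface.*

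*Proof.* Suppose that the 1-jets agree at $p$. In a chart centred at $p$ with $g(0)=\eta$, write $\psi_2^{-1}\circ\psi_1=\mathrm{id}+X$. The isometry equation gives, on $B_\rho$ and as $\rho\to0$,
$$
|LX|\le o(1)|\partial X|+C|g(z+X)-g(z)| .\tag{2.1}
$$
Assume that for all small $\rho$ the field $X$ vanishes on a ball of radius $\rho/4$ inside $B_\rho$. The inequalities of Korn and Sobolev then give, with $C$ independent of $\rho$,
$$
\|\partial X\|_{L^2(B_\rho)}+\|X\|_{L^{2d/(d-2)}(B_\rho)}\le C\|LX\|_{L^2(B_\rho)} .
$$
The maps $\mathrm{id}+\tau X$, $0\le\tau\le1$, are uniformly bi-Lipschitz on $B_\rho$. Integration in $\tau$ therefore bounds the $L^2$ norm of the last term in (2.1) by $C\|\partial g\|_{L^d(B_{2\rho})}\|X\|_{L^{2d/(d-2)}(B_\rho)}$. Since $\partial g\in L^d_{\rm loc}$, the right-hand side of (2.1) can be absorbed, and $X=0$ near $p$.

If $\psi_1=\psi_2$ on a spacelike hypersurface, their differentials agree there, because both preserve the future unit normal. The field equal to $X$ on one side and to zero on the other is then $C^1$ and satisfies (2.1). So $\psi_1=\psi_2$ on an open set.

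Let $O$ be the interior of $\{\psi_1=\psi_2\}$. If $\partial O\neq\emptyset$, some coordinate ball in $O$ touches $\partial O$, and the argument above applies at the point of contact. This is a contradiction. ∎

The following theorem is the only deep input that we use, and the only place where the value of $s_n$ matters. Consider
$$
A^{ab}(u)\partial_a\partial_bu=q(u)(\partial u,\partial u),\tag{2.2}
$$
where $A$ is Lorentzian, $A^{00}=-1$, and $A$, $A^{-1}$, $q$ are smooth and bounded together with their derivatives.

**Theorem 2.3** (Smith and Tataru [22] for $n\le5$; Tataru [23] for $n\ge6$). *Let $\sigma>s_n$. There are $T,C>0$ such that, for data of norm at most one in $H^\sigma\oplus H^{\sigma-1}$, equation (2.2) has a solution $u\in C_tH^\sigma\cap C^1_tH^{\sigma-1}$ on $[-T,T]\times\mathbb R^n$ with*
$$
\|\partial u\|_{L^\infty H^{\sigma-1}}+\|\partial u\|_{L^2L^\infty}\le C .
$$
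*For $1\le r\le\sigma$, the equation $A^{ab}(u)\partial_a\partial_bw=0$ with data $(w_0,w_1)\in H^r\oplus H^{r-1}$ at any time in $[-T,T]$ has a solution in $C_tH^r\cap C^1_tH^{r-1}$. For $\rho<r+1-s_n$ it satisfies*
$$
\|w\|_{L^\infty H^r}+\|\partial_tw\|_{L^\infty H^{r-1}}+\|\Lambda^\rho w\|_{L^2L^\infty}+\|\Lambda^{\rho-1}\partial w\|_{L^2L^\infty}\le C_{r,\rho}\|(w_0,w_1)\|_{H^r\oplus H^{r-1}} .
$$

The unknown may be vector valued; compare [1, Section 1.2]. For $n\ge6$ the statement combines the existence theorem of [23] with the Strichartz estimates proved there for $\partial A\in L^1L^\infty$, which lose $1/6$ of a derivative.

We also use two standard consequences of the energy inequality when $\partial u\in L^1L^\infty$. First, higher Sobolev regularity of the data persists on the whole time interval. Second, the speed of propagation is finite. Suppose that $A(u)$ is close to $\eta^{-1}$, and that $w\in C_tH^1\cap C^1_tL^2$ satisfies $|A^{ab}(u)\partial_a\partial_bw|\le C|\partial u||\partial w|$ on $\{|x|+2|t|<R\}$. If the data of $w$ vanish for $|x|<R$, then $w=0$ on that set. The same holds for each half of the set separately. For such $w$ the energy inequality is justified by mollifying in $x$ and using Friedrichs' lemma.

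We say that data on $\{|x|<20\}$ have *size $\epsilon$* if $\|\gamma_{ij}-\delta_{ij}\|_{H^\sigma}+\|K\|_{H^{\sigma-1}}\le\epsilon$ there.

**Proposition 2.4.** *Let $\sigma>s_n$ and $s_n-2<\kappa<\sigma-2$. There is $\delta>0$ such that, for $\epsilon$ small, vacuum data of size $\epsilon$ give rise to a metric $\bar g$ on $\mathbb R^d$ with the following properties.*

*(a) On $B_5$ the metric $\bar g$ is vacuum, is in wave coordinates, and induces the given data on $\{t=0\}$.*

*(b) The metric, and likewise its inverse, satisfies*
$$
\|\bar g-\eta\|_{H^\sigma(\mathbb R^d)}+\|\partial\bar g\|_{L^\infty L^n}+\|\partial\bar g\|_{L^2L^\infty}\lesssim\epsilon,\qquad
\|\partial\bar g(\cdot-z)-\partial\bar g\|_{L^2L^\infty}\lesssim\epsilon|z|^\delta .\tag{2.3}
$$

*(c) On $|t|\le1$, the solution of $\bar g^{ab}\partial_a\partial_bw=f$ with zero data at $t=0$ satisfies*
$$
\|w\|_{L^\infty L^2}+\|\partial w\|_{L^\infty L^2}+\|\Lambda^{-\kappa}w\|_{L^2L^\infty}\lesssim\|f\|_{L^1L^2}.\tag{2.4}
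$$

*(d) If the data are in $H^s_{\rm loc}\oplus H^{s-1}_{\rm loc}$ with $s\ge\sigma$, then $\partial_t^k(\bar g-\eta)\in C_tH^{s-k}$ for $0\le k\le s$, and $\bar g-\eta\in H^s(\mathbb R^d)$.*

*Proof.* With $\Gamma_\nu=g^{ab}(\partial_ag_{b\nu}-\frac12\partial_\nu g_{ab})$ one has
$$
-2R_{\mu\nu}=g^{ab}\partial_a\partial_bg_{\mu\nu}-(L\Gamma)_{\mu\nu}+Q_{\mu\nu}(g)(\partial g,\partial g),\tag{2.5}
$$
where $Q$ is a quadratic form depending smoothly on $g$. Cut the data off to flat ones, leaving them unchanged for $|x|\le19$. At $t=0$ take unit lapse and zero shift, and choose $\partial_tg_{0\nu}$ so that $\Gamma_\nu=0$.

Dropping $L\Gamma$ from (2.5) and dividing by $-g^{00}$ gives a system (2.2) for $u=g-\eta$, whose coefficients we modify away from $u=0$. After a fixed rescaling, Theorem 2.3 provides a solution for $|t|\le6$. We have
$$
\|q(u)(\partial u,\partial u)\|_{H^{\sigma-1}}\lesssim\|\partial u\|_{L^\infty}\|\partial u\|_{H^{\sigma-1}} .
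$$
The linear estimate with $r=\sigma$, Duhamel's formula and Gronwall's lemma therefore give, for some $\delta_0>0$,
$$
\|u\|_{L^\infty H^\sigma}+\|\partial_tu\|_{L^\infty H^{\sigma-1}}+\|\Lambda^{\delta_0}\partial u\|_{L^2L^\infty}\lesssim\epsilon .
$$
Put $\bar g=\eta+\chi(t)u$, where $\chi\in C_c^\infty(-6,6)$ equals one on $[-5,5]$. The linear estimate with $r=1$ gives (c).

Differentiating the equation in $t$ gives $\partial_t^ku\in C_tH^{s-k}$ for $k\le\lfloor s\rfloor+1$, by induction and B1. For $k\ge s$ we have $|\tau|^s\le\langle\xi\rangle^s+|\tau|^k\langle\xi\rangle^{s-k}$. This proves (d) and, with $s=\sigma$, the first part of (2.3).

For the second part, split $\partial\bar g$ at spatial frequency $N$. The high frequencies contribute $C\epsilon N^{-\delta_0}$. By Bernstein's inequality the low ones contribute $C|z|N^{n/2}\|\partial^2\bar g\|_{L^2L^2}$. Now optimise in $N$. The bounds for the inverse follow after decreasing $\delta$, since $\bar g$ is Hölder continuous.

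Finally, $2R_{\mu\nu}=(L\Gamma)_{\mu\nu}$. The contracted Bianchi identity holds for $H^\sigma$ metrics by density and B1, and it yields $|g^{ab}\partial_a\partial_b\Gamma|\lesssim|\partial g||\partial\Gamma|$. The constraints give $\partial_t\Gamma=0$ for $t=0$, $|x|<19$. As $\Gamma\in C_tH^1\cap C^1_tL^2$, finite speed of propagation shows that $\Gamma=0$ on $B_5$. ∎

## 3 Local uniqueness

Throughout this section $\sigma>s_n$ and $\sigma-\frac12\notin\mathbb Z$. The number $\epsilon$ is sufficiently small, and $\bar g$ is the metric of Proposition 2.4.

**Theorem 3.1.** *Let $g$ be a vacuum metric on $B_5$ with $\|g-\eta\|_{H^\sigma(B_5)}\le\epsilon$, inducing the same data as $\bar g$ on $\{t=0\}$. Then there is a diffeomorphism $\phi$ of $\mathbb R^d$, equal to the identity on $\{t=0\}$, such that*
$$
\|\phi-\mathrm{id}\|_{H^{\sigma+1}}\lesssim\epsilon,\qquad \phi^*g=\bar g\ \text{ on }\Diamond .
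$$

### 3.1 A causal gauge

Let
$$
\mathcal V=\{v:|v'|<v^0\},\qquad \Omega=\{t<1-|x|/2\}.
$$
Then $\Omega-\overline{\mathcal V}\subset\Omega$. We call a convolution operator *causal* if its kernel has compact support in $\overline{\mathcal V}$. A causal operator preserves the property of being supported in $\{t\ge0\}$, and its output on $\Omega$ depends only on its input on $\Omega$.

Choose $\theta_\mu\in C^\infty_c(\mathcal V\cap\{v^0>1\})$ with $\int\theta_\mu(v)v^a\,dv=\delta^a_\mu$. This is possible because the $v^a$ are linearly independent on every open set. For a symmetric tensor $h$ put
$$
(\mathcal Rh)_\mu(z)=\frac12\int_0^1\!\!\int\theta_\mu(v)\,v^av^b\,h_{ab}(z-\rho v)\,dv\,d\rho .\tag{3.1}
$$
This operator is causal. Since $v^av^b(LX)_{ab}(z-\rho v)=-2\frac{d}{d\rho}v^bX_b(z-\rho v)$, we have
$$
\mathcal RLX=X\quad\text{on }\{t<1\},\qquad\text{whenever }\operatorname{supp}X\subset\{t\ge0\}.\tag{3.2}
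$$

The entries of the Fourier multiplier of $\mathcal R$ have the form $\int_0^1\hat\vartheta(\rho\xi)\,d\rho$ with $\vartheta\in C_c^\infty$. Their derivatives of order $k$ are thus $O(\langle\xi\rangle^{-1-k})$, and $\mathcal R$ maps $H^r$ to $H^{r+1}$ for every $r$. The causal operator
$$
P=L\mathcal R
$$
has order zero. It is bounded on $L^pL^2$ for $1<p<\infty$, by Mikhlin's theorem in $t$ for Hilbert space valued functions.

The key to Theorem 3.1 is the following proposition, which we prove in Section 3.2.

**Proposition 3.2.** *Let $h$ be supported in $\{t\ge0\}$, with $\|h\|_{H^\sigma(\mathbb R^d)}\lesssim\epsilon$. If $\bar g+h$ is vacuum on $\Omega\cap\{t>0\}$ and $\mathcal Rh=0$ on $\Omega$, then $h=0$ on $\Omega$.*

*Proof of Theorem 3.1.* After a cut-off we may assume that $g$ is defined on $\mathbb R^d$, is vacuum on $B_4$, and satisfies $\|g-\eta\|_{H^\sigma}\lesssim\epsilon$.

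*Step 1: matching the traces.* We first arrange that $h=g-\bar g$ satisfies
$$
\partial_t^kh=0\quad\text{on }B_4\cap\{t=0\},\qquad 0\le k<\sigma-\tfrac12 .\tag{3.3}
$$
At stage $k$ we pull $g$ back by $\mathrm{id}+X_k$, where $\partial_t^jX_k=0$ for $j\le k$ and $\partial_t^{k+1}X_k=Y_k$ on $\{t=0\}$. The field $Y_k$ will be $O(\epsilon)$ in $H^{\sigma-k-1/2}(\mathbb R^n)$, so by B3 we can take $\|X_k\|_{H^{\sigma+1}}\lesssim\epsilon$. The formulae for traces used below follow from the smooth case by density.

For $k=0$ take $Y_0=\bar N\nu+\bar\beta^j\partial_j-\partial_t$. Here $\nu$ is the future unit normal for $g$, and $\bar N,\bar\beta$ are the lapse and shift of $\bar g$. The new metric has the same lapse, shift and induced metric as $\bar g$ on the disc, which is (3.3) for $k=0$.

For $k\ge1$ the pull-back leaves the traces of order less than $k$ unchanged. It adds $\delta^0_\mu g_{\nu a}Y_k^a+\delta^0_\nu g_{\mu a}Y^a_k$ to $\partial_t^kg_{\mu\nu}$. We choose $Y_k$ so that $\partial_t^kh_{0\nu}=0$.

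The components $\partial_t^kh_{ij}$ then vanish automatically. For $k=1$ this is the equality of the extrinsic curvatures. For $k\ge2$, (2.5) shows that the trace of $-2\partial_t^{k-2}R_{ij}$ equals $g^{00}\partial_t^kg_{ij}$ plus an expression in the traces of lower order and their tangential derivatives. Both metrics are vacuum, so $\partial_t^kh_{ij}=0$.

Let $\phi_0$ be the composition of these finitely many maps. Take $\chi\in C_c^\infty(B_4)$ equal to one on $B_3$, and set
$$
g_+=\bar g+\mathbf 1_{t>0}\,\chi\,(\phi_0^*g-\bar g).
$$
By (3.3) and B3, $\|g_+-\eta\|_{H^\sigma}\lesssim\epsilon$. The metric $g_+$ is vacuum on $B_3\cap\{t>0\}$.

*Step 2: imposing the gauge.* For $X$ small in $H^{\sigma+1}$, put $h_X=(\mathrm{id}+X)^*g_+-\bar g$. Expanding the pull-back and using B1 and B2 gives
$$
\|h_X-LX\|_{H^\sigma}\lesssim\epsilon+\|X\|_{H^{\sigma+1}}^2 .
$$
Let $\mathcal B$ be the set of fields supported in $\operatorname{supp}\chi\cap\{t\ge0\}$ with $\|X\|_{H^{\sigma+1}}\le C_0\epsilon$. For $C_0$ large and $\epsilon$ small, the map
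$$
X\mapsto\chi\,\mathcal R(LX-h_X)
$$
sends $\mathcal B$ to itself.

The set $\mathcal B$ is convex, and compact in $C^1$. If $X_j\to X$ in $C^1$ within $\mathcal B$, then $LX_j-h_{X_j}$ converges uniformly, is independent of $j$ outside $B_4$, and is bounded in $H^\sigma$. It thus converges in $H^{\sigma'}$ for all $\sigma'<\sigma$, so the map is continuous in $C^1$. Schauder's theorem provides a fixed point $X_+$. Since $\chi=1$ on $\Omega\cap\{t\ge0\}$, (3.2) gives $\mathcal Rh_{X_+}=0$ on $\Omega$.

*Step 3: conclusion.* The diffeomorphism $\mathrm{id}+X_+$ fixes $\{t\le0\}$ pointwise and maps $\Omega\cap\{t>0\}$ into $B_3\cap\{t>0\}$. So Proposition 3.2 applies, and $h_{X_+}=0$ on $\Omega$. Reversing time gives a field $X_-$ supported in $\{t\le0\}$ with the corresponding property. Take $\phi=\phi_0\circ(\mathrm{id}+X_++X_-)$. ∎

### 3.2 Proof of Proposition 3.2

Write $g=\bar g+h$, and set
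$$
G=\bar g^{ab}\partial_a\partial_bh,\qquad m=\|G\|_{L^1L^2(\Omega)} .
$$
The number $m$ is finite, since $\sigma>2$ and only times $0\le t\le1$ contribute. Let $w$ solve $\bar g^{ab}\partial_a\partial_bw=\mathbf 1_\Omega G$ for $t<1$, with $w=0$ for $t\le0$. By finite speed of propagation, $w=h$ on $\Omega$. Hence (2.4) and Sobolev's inequality give
$$
\|\partial h\|_{L^\infty L^2(\Omega)}+\|h\|_{L^\infty L^{2n/(n-2)}(\Omega)}\lesssim m .\tag{3.4}
$$
It suffices to prove that $m\lesssim\epsilon m$.

*The equation.* Let $W=\Gamma(g)-\Gamma(\bar g)$. Subtracting the identities (2.5) for the two metrics, we find $G=LW+F$ on $\Omega$, where
$$
|F|\lesssim|h||\partial^2h|+|\partial h|^2+|h||\partial^2\bar g|+|\partial\bar g||\partial h|+|h||\partial\bar g|^2 .\tag{3.5}
$$
The field $W$ is supported in $\{t\ge0\}$. By (3.2) and causality, $LW=PLW=P(G-F)$ on $\Omega$. Thus $W$ is eliminated:
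$$
G=PG+F-PF\quad\text{on }\Omega .\tag{3.6}
$$

*The term $PG$.* The operator $P$ commutes with derivatives, and the gauge condition gives $Ph=0$ on $\Omega$. Therefore, on $\Omega$,
$$
PG=[P\partial_a,\bar g^{ab}]\,\partial_bh-P\big((\partial_a\bar g^{ab})\,\partial_bh\big).
$$
By causality we may replace $\partial_bh$ here by $f=\mathbf 1_\Omega\partial_bh$. The last term is then $O(\epsilon m)$ in $L^2L^2$, by (2.3) and (3.4).

The first term is a commutator of Calderón type, which we estimate directly. By (3.1), the entries of $P\partial_a$ are sums of operators
$$
Tf(z)=\int_0^1\rho^{-2}\!\int\omega(v)f(z-\rho v)\,dv\,d\rho ,
$$
where $\omega$ is a second derivative of a function in $C_c^\infty(\mathcal V)$. The integral is the limit in $H^{-1}$ of its truncations to $\rho>\rho_0$, and the bounds below are uniform in $\rho_0$.

Let $A$ be a component of $\bar g^{-1}$. By (2.3),
$$
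A(z-y)-A(z)=-y^c\partial_cA(z)+E_y(z),\qquad\|E_y\|_{L^2L^\infty}\lesssim\epsilon|y|^{1+\delta}.
$$
Consequently
$$
[T,A]f=-\partial_cA\;T^cf+\int_0^1\rho^{-2}\!\int\omega(v)\,E_{\rho v}\,f(\cdot-\rho v)\,dv\,d\rho ,
$$
where $T^c$ has multiplier $\int_0^1\rho^{-1}\widehat{v^c\omega}(\rho\xi)\,d\rho$. This multiplier is bounded because $\int v^c\omega\,dv=0$. Hölder's inequality now gives
$$
\|[T,A]f\|_{L^1L^2}\lesssim\epsilon\Big(1+\int_0^1\rho^{\delta-1}d\rho\Big)\|f\|_{L^2L^2} .
$$
Altogether,
$$
\|PG\|_{L^1L^2(\Omega)}\lesssim\epsilon m .\tag{3.7}
$$

*The term $F$.* Choose $0<\alpha<\frac12$ with $\kappa+\alpha<\sigma-2$. Define $b>2$ and $p\in(1,2)$ by $1/b=\frac12-\alpha$ and $1/p=\frac12+1/b$. We claim that
$$
\|F\|_{L^pL^2(\Omega)}\lesssim\epsilon m .\tag{3.8}
$$
The last two terms of (3.5) are $O(\epsilon m)$ in $L^2L^2(\Omega)$, by (2.3), (3.4) and Hölder's inequality.

For the other three we use a dyadic decomposition with kernels supported in a cone, as in [19]. Take $\varphi\in C_c^\infty(\mathcal V)$ with integral one and with vanishing moments of orders $1,\dots,\lceil\sigma\rceil$. Put $\varphi^{(\lambda)}=\lambda^d\varphi(\lambda\,\cdot)$, and for any $u$ set
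$$
u_1=\varphi*u,\qquad u_\lambda=(\varphi^{(\lambda)}-\varphi^{(\lambda/2)})*u\quad(\lambda=2,4,8,\dots).
$$
For $0\le j\le2$ we have
$$
\|\partial^jh_\lambda\|_{L^bL^2}+\|\partial^j(\bar g-\eta)_\lambda\|_{L^bL^2}\lesssim\epsilon\lambda^{j+\alpha-\sigma},\tag{3.9}
$$
$$
\|\partial^jh_\lambda\|_{L^2L^\infty(\Omega)}\lesssim m\lambda^{j+\kappa},\tag{3.10}
$$
$$
\|h_\lambda\|_{L^\infty L^2(\Omega)}\lesssim m\lambda^{-1},\qquad\|\partial^2\bar g_\lambda\|_{L^2L^\infty}\lesssim\epsilon\lambda^{1-\delta}.\tag{3.11}
$$
Indeed, (3.9) follows from Plancherel's theorem, the moment conditions and the embedding $H^\alpha(\mathbb R^d)\subset L^bL^2$. By causality, $h_\lambda=w_\lambda$ on $\Omega$. So (3.10) follows from (2.4) and the bound $\|\partial^j\Lambda^\kappa\varphi^{(\lambda)}\|_{L^1}\lesssim\lambda^{j+\kappa}$. Finally, (3.11) follows from (2.4) and (2.3), because the kernels have mean zero for $\lambda>1$.

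The first two terms of (3.5) are bounded by sums of products $|\partial^ih_\mu||\partial^jh_\lambda|$ with $i+j=2$ and $\mu\le\lambda$. By (3.9) and (3.10), their norms in $L^pL^2(\Omega)$ add up to at most
$$
C\epsilon m\sum_{\mu\le\lambda}\mu^{i+\kappa}\lambda^{j+\alpha-\sigma}\lesssim\epsilon m\sum_\lambda\lambda^{2+\kappa+\alpha-\sigma}\lesssim\epsilon m .
$$
The same calculation covers $|h_\mu||\partial^2\bar g_\lambda|$ for $\mu\le\lambda$. For $\mu>\lambda$, (3.11) bounds these products in $L^2L^2(\Omega)$ by a total of
$$
C\epsilon m\sum_{\mu>\lambda}\mu^{-1}\lambda^{1-\delta}\lesssim\epsilon m .
$$
This proves (3.8).

On $\Omega$ we have $PF=P(\mathbf 1_\Omega F)$, and $P$ is bounded on $L^pL^2$. Hence (3.6)–(3.8) give $m\lesssim\epsilon m$. So $m=0$, and $h=0$ on $\Omega$ by (3.4). ∎

## 4 Global uniqueness

### 4.1 An abstract theorem

In this subsection all space-times are vacuum and of class $H^\sigma$, for a fixed $\sigma>d/2$. We consider the following hypotheses.

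**H1.** Every point of $\Sigma$ has a neighbourhood which admits a development.

**H2.** If $M_1,M_2$ are developments of $V_1,V_2$ and $y\in V_1\cap V_2$, there is a local isometry $\psi$ from a neighbourhood of $i_1(y)$ into $M_2$ with $\psi\circ i_1=i_2$.

**H3.** Let $f$ be a $C^1$ function near $p\in M_1$, with $df(p)$ timelike. Let $\psi$ be a $C^1$ map from a neighbourhood of $p$ into $M_2$ which is a local isometry on $\{f<f(p)\}$. Then some local isometry, defined on a neighbourhood of $p$, agrees there with $\psi$ on $\{f<f(p)\}$.

**H4.** Every space-time is covered by nearly Minkowskian charts in which $\partial g\in L^1L^\infty$.

**Theorem 4.1.** *Assume H1–H4. Then $\Sigma$ has a development into which every development of every open subset of $\Sigma$ embeds isometrically, compatibly with the initial embeddings.*

We denote by $M^\pm$ the parts of a development to the future and to the past of $S$ (Lemma A.1). Let $M_1,M_2$ be developments of $V_1,V_2$. A *common domain* is an open set $U\subset M_1$ with a local isometry $\psi:U\to M_2$ such that:

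- every causal curve joining a point of $U$ to $S_1$ lies in $U$;
- if $i_1(y)\in U$, then $y\in V_2$ and $\psi(i_1(y))=i_2(y)$.

**Proposition 4.2.** *Assume H2–H4. There is a largest common domain $(U,\psi)$, and $U\cap S_1=i_1(V_1\cap V_2)$. The map $\psi$ is injective, and $(\psi(U),\psi^{-1})$ is the largest common domain of $M_2$ and $M_1$. The graph of $\psi$ is closed in $M_1\times M_2$.*

We first show how this implies the theorem.

*Proof of Theorem 4.1.* Developments have the cardinality of the continuum. So there is a set $\{M_\alpha\}$ containing a copy of every development of every open subset of $\Sigma$. Let $\psi_{\alpha\beta}$ be the maps given by Proposition 4.2. The composition of two of them, on the set where it is defined, is again a common domain. Hence they define an equivalence relation on $\bigsqcup M_\alpha$. Let $M$ be the quotient.

Each $M_\alpha$ is an open subset of $M$, so $M$ inherits an atlas and a vacuum metric. It is Hausdorff because the graphs of the $\psi_{\alpha\beta}$ are closed. By H1 the initial embeddings combine to an embedding of all of $\Sigma$, with image $S$. The complement of $S$ is the disjoint union of the open sets $M^\pm=\bigcup M_\alpha^\pm$.

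An inextendible causal curve in $M$ enters some $M_\alpha$. Its maximal arcs there are inextendible in $M_\alpha$, so it meets $S$. When future directed it can cross $S$ only from $M^-$ to $M^+$, so it meets $S$ exactly once. In particular there are no closed causal curves.

It remains to prove that $M$ is second countable. Geroch's argument [9] uses more regularity of the connection than we have, so we argue causally. For $B\subset M^\pm$, let $D(B)$ be the set of $q\in M^\pm$ such that every causal curve from $q$ to $S$ meets $B$.

Let $O_0$ be a countable union of $M_\alpha$'s containing $S$. Given a second countable open set $O_k$, choose a countable base $\mathcal B_k$ for it, closed under finite unions. Let $O_{k+1}$ be the union of $O_k$ with the interiors of those sets $D(B)$, $B\in\mathcal B_k$, which are defined and second countable. Then $O=\bigcup O_k$ is second countable. We show that $O=M$.

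Suppose that $M^+_\alpha\not\subset O$; the past is treated in the same way. Lemma A.2 gives $p\in M_\alpha^+\setminus O$ and a function $f$, with $df(p)$ positive on future causal vectors, such that $\{f<f(p)\}\subset O$ near $p$. Zoom in at $p$ with $df(p)$ proportional to $dt$. We obtain a nearly Minkowskian chart $B_{2000}\subset M^+$ in which the disc $\{t=-1,\ |x|\le3\}$ lies in $O$. By compactness, this disc lies in some $B\in\mathcal B_k$ with $B\subset B_4$. Then $p$ is an interior point of $D(B)$.

We claim that $D(B)\subset\overline{B_{100}}$. From $q\in M^+\setminus\overline{B_{100}}$, follow a causal curve towards $S$. If it reaches $\partial B_{100}$, continue instead along a straight line of direction $(-1,v')$, $|v'|\le\frac14$, which misses $B_4$. Such a line exists, because $B_4$ subtends an angle of less than $5^\circ$ there. After coordinate time $1000$ we are in the timelike past of every point of $B_4$. No continuation to $S$ can then meet $B_4$, as there are no closed causal curves. So $q\notin D(B)$.

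Thus $D(B)$ is second countable, and $p\in O_{k+1}$. This is a contradiction. ∎

*Proof of Proposition 4.2.* Given two common domains, each component of their intersection meets $S_1$. By Proposition 2.2 the two maps agree on the intersection. So the union $(U,\psi)$ of all common domains is a common domain.

In a nearly Minkowskian adapted chart, a causal curve from a point of $\rho\Diamond$ to $S_1$ stays in $\rho\Diamond$. Hence H2 gives $U\cap S_1=i_1(V_1\cap V_2)$.

Since $\psi$ preserves causal curves, it maps $U\cap M_1^\pm$ into $M_2^\pm$. Let $c$ be a causal curve from $\psi(q)$ to $S_2$, and lift it through $\psi$ starting at $q$. By Lemma A.1 any partial lift has finite length, and so has an end point. That point lies on a causal curve from $q$ to $S_1$, hence in $U$. Therefore all of $c$ lifts, and the lift ends on $S_1$.

If $\psi(q)=\psi(q')$, the two lifts end at the same point, because $\psi$ is injective on $U\cap S_1$. They therefore coincide, and $q=q'$. We have also shown that $(\psi(U),\psi^{-1})$ is a common domain. By symmetry it is the largest one.

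Let $\mathcal G$ be the graph of $\psi$. The set
$$
\mathcal H=\overline{\mathcal G}\setminus\mathcal G=\overline{\mathcal G}\setminus(U\times M_2)
$$
is closed, and we must show that it is empty. Consider $(p_1,p_2)\in\mathcal H$, and points $q_k\in U$ with $q_k\to p_1$ and $\psi(q_k)\to p_2$.

Suppose that $p_1=i_1(y)$. Short causal curves join $q_k$ to points $i_1(y_k)$ with $y_k\to y$, and their images join $\psi(q_k)$ to $i_2(y_k)$. By Lemma A.1 the points $i_2(y_k)$ stay in a compact subset of $S_2$. So $y\in V_2$ and $p_1\in U$, which is false. By symmetry $p_2\notin S_2$.

Thus $\mathcal H$ is the union of the two closed sets $\mathcal H^\pm=\mathcal H\cap(M_1^\pm\times M_2^\pm)$, and it suffices to treat $\mathcal H^+$. The next lemma adapts the parallel transport argument of [21] to the charts of H4.

**Lemma 4.3.** *Let $(p_1,p_2)\in\mathcal H^+$. Near $p_1$, the set $U$ is the region below a Lipschitz graph, and $\psi$ is the restriction of a $C^1$ map $\tilde\psi$ with $\tilde\psi(p_1)=p_2$.*

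*Proof.* Take a chart as in H4, centred at $p_1$ and contained in $M_1^+$. Past-directed steep segments which start in $U$ stay in $U$. This gives the first assertion, and shows that $c(\tau)=(-\tau,0)$ lies in $U$ for $0<\tau\le\tau_0$.

Given $\tau$, a steep segment joins $q_k$ to $c(\tau)$ for large $k$. So $\psi\circ c|_{[\tau,\tau_0]}$ is part of a past-directed causal curve in $M_2^+$ starting at $\psi(q_k)$. By Lemma A.1 its length is bounded independently of $\tau$. Hence $\psi(c(\tau))$ has a limit $p_2'$ as $\tau\to0$. Take a chart as in H4 around $p_2'$.

Let $t_1,t_2$ be the two time coordinates, and let $|\partial g_a|\le\mu_a(t_a)$ with $\mu_a\in L^1$. Consider a steep segment in $U$ whose image lies in the second chart. Both curves are causal, so along almost every nearby translate of the segment equation (B.1) gives
$$
\Big|\frac d{d\tau}\partial\psi\Big|\le C\big(\mu_1(t_1)|\dot t_1|+\mu_2(t_2)|\dot t_2|\big)|\partial\psi| .
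$$
The functions $t_1,t_2$ are monotone along these curves. By Gronwall's lemma, $|\partial\psi|$ varies along the translate by at most a fixed factor. By continuity the same holds on the segment itself.

In particular $\partial\psi(c(\tau))$ is bounded as $\tau\to0$. For $q\in U\cap B_{\tau/4}$, the segment from $c(\tau)$ to $q$ is steep and lies in $U$. As long as its image stays in the second chart, that image has length at most $C\tau$. For small $\tau$ it therefore cannot leave the chart.

It follows that $\partial\psi$ is bounded on $U$ near $p_1$, and that $\psi(q)\to p_2'$ as $q\to p_1$. Hence $p_2'=p_2$.

We have $\partial g_a\in L^\ell_{\rm loc}$ for some $\ell>d$. The map $\psi$ is injective, and its Jacobian is bounded below because it is an isometry. So (B.1) shows that $\psi\in W^{2,\ell}$ on $U$ near $p_1$. Extension across the Lipschitz boundary and Morrey's embedding produce $\tilde\psi$. ∎

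Suppose now that $\mathcal H^+\neq\emptyset$. Let $(p_1,p_2)\in\mathcal H^+$ and $f$ be given by Lemma A.2, and put $F(q)=f(q,\tilde\psi(q))$. By continuity, the differential of $\tilde\psi$ at $p_1$ preserves future causal vectors. So $dF(p_1)$ is positive on them, and is timelike.

If $q\in\partial U$ is close to $p_1$, then $(q,\tilde\psi(q))\in\mathcal H^+$, so $F(q)\ge F(p_1)$. In a suitable neighbourhood of $p_1$, the set $\{F<F(p_1)\}$ is connected, avoids $\partial U$, and contains points $c(\tau)\in U$. It is therefore contained in $U$.

By H3 there is a local isometry $\psi'$ near $p_1$ which agrees with $\psi$ on this set. By Lemma 4.3, $p_1$ has arbitrarily small neighbourhoods whose intersection with $U$ is connected. Proposition 2.2 then gives $\psi'=\psi$ on $U$ near $p_1$.

Choose coordinates centred at $p_1$ with $g_1(0)=\eta$ and $dF(0)$ a positive multiple of $dt$. Set
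$$
E=\{-\beta<t<\beta-|x|/2\}.
$$
For small $\beta$, past-directed causal curves leave $E$ through its base, and the base lies in $\{F<F(p_1)\}\subset U$. So $\psi$ and $\psi'$ make $U\cup E$ a common domain. It contains $p_1$, which contradicts the maximality of $U$. ∎

### 4.2 Proof of Theorem 1.1

Fix $\sigma\in(s_n,s)$ with $\sigma-\frac12\notin\mathbb Z$. We verify H1–H4.

*H1.* Near $y\in\Sigma$ choose coordinates with $\gamma_{ij}(y)=\delta_{ij}$, and zoom in. By B4 the data have small size. Proposition 2.4 provides the development $(\Diamond,\bar g)$, which is even of class $H^s$.

*H2.* Take adapted charts for $M_1$ and $M_2$ over the same coordinates on $\Sigma$, normalised as above. A linear change $(t,x)\mapsto(at,x+bt)$ in each keeps the chart adapted and achieves $g_1(0)=g_2(0)=\eta$. After zooming in, Theorem 3.1 applies to both metrics with the same $\bar g$, and gives maps $\phi_1,\phi_2$. Take $\psi=\phi_2\circ\phi_1^{-1}$.

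*H4.* After zooming in, $\|g-\eta\|_{H^\sigma(B_{30})}\le\epsilon$. Call $t_0\in(-\frac12,-\frac14)$ *good* if $g$ induces vacuum data of size $C\epsilon$ on $\{t=t_0,\ |x|<20\}$. The Gauss and Codazzi equations hold almost everywhere, and $H^\sigma(\mathbb R^d)\subset L^2_tH^\sigma\cap H^1_tH^{\sigma-1}$. By Fubini's theorem and Chebyshev's inequality, the good times have positive measure if $C$ is large.

For a good time, apply Proposition 2.4 and Theorem 3.1, translated by $t_0$. We obtain $\bar g$ and $\phi$ such that
$$
\phi^*g=\bar g\ \text{ on }\ \Diamond'=(t_0,0)+\Diamond,\qquad[t_0,0]\times\{0\}\subset\phi(\Diamond').\tag{4.1}
$$
The inclusion holds because $\phi$ is close to the identity. So $\phi^{-1}$ is a wave-coordinate chart around the origin in which $\partial g\in L^2L^\infty$. This proves H4.

Almost every slice of an $H^s_{\rm loc}$ metric carries $H^s_{\rm loc}\oplus H^{s-1}_{\rm loc}$ data. Proposition 2.4(d) therefore adds the following:

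> $(*)$ If $g\in H^s_{\rm loc}$ on $B_{30}\cap\{-\frac12<t<-\frac14\}$, then the origin has a chart in which $g\in H^s_{\rm loc}$ and which has the properties in point 2 of Theorem 1.1.

*H3.* By linear changes of coordinates, and time reversal if necessary, we may assume that
$$
p=0,\quad\psi(0)=0,\quad\partial\psi(0)=\mathrm{Id},\quad g_1(0)=g_2(0)=\eta ,
$$
and that $df(0)$ is a positive multiple of $dt$. Zoom in on both sides. Then $\|g_a-\eta\|_{H^\sigma(B_{40})}\le\epsilon$, and on $B_{40}\cap\{t<-\frac1{10}\}$ the map $\psi$ is a local isometry which is $\epsilon$-close to the identity in $C^1$.

Lemma B.1(ii), applied on finitely many balls of fixed radius, shows that $\psi-\mathrm{id}$ is $O(\epsilon)$ in $H^{\sigma+1}$ on $B_{39}\cap\{t<-\frac18\}$. Let $\chi$ be a cut-off supported in that set and equal to one on $B_{30}\cap\{t<-\frac15\}$. Put $\psi_0=\mathrm{id}+\chi(\psi-\mathrm{id})$.

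On $B_{30}$, the vacuum metrics $g_1$ and $\psi_0^*g_2$ are $O(\epsilon)$-close to $\eta$ in $H^\sigma$, and they coincide for $t<-\frac15$. So (4.1) holds for both with the same $t_0$ and $\bar g$, and with maps $\phi_1,\phi_2$. The local isometry $\psi_0\circ\phi_2\circ\phi_1^{-1}$ is defined near $[t_0,0]\times\{0\}$ and equals $\psi$ on $\{t=t_0\}$. By Proposition 2.2 it equals $\psi$ near $[t_0,0)\times\{0\}$, and hence on $\{f<f(p)\}$ near $p$. This proves H3.

Let $M_\sigma$ be the development given by Theorem 4.1.

*Regularity.* Let $O$ be the open set of points of $M_\sigma$ which have a chart, compatible with the $H^{\sigma+1}$ atlas, in which $g\in H^s_{\rm loc}$. By Lemma B.1(i), these charts form an $H^{s+1}$ atlas on $O$. By the verification of H1, this atlas contains adapted charts covering $S$.

Suppose that $M_\sigma^+\not\subset O$. Apply Lemma A.2 to $M_\sigma^+\setminus O$ and zoom in at the resulting point $p$. We obtain coordinates $z$ in which $\|g-\eta\|_{H^\sigma(B_{40})}\le\epsilon/2$, and in which the compact set
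$$
A=\overline{B_{35}}\cap\{-1\le t\le-\tfrac18\}
$$
lies in $O$.

Choose finitely many cut-offs $\chi_j$, of class $H^{s+1}$ for the atlas of $O$ and compactly supported in its charts, with $\sum\chi_j=1$ near $A$. Let $z_{(j)}$ be a mollification of $z$ in the $j$-th chart, and put
$$
z'=z+\sum\chi_j\,(z_{(j)}-z).
$$
Near $A$, the functions $z'$ are of class $H^{s+1}$ for the atlas of $O$. Moreover, $z'-z$ can be made arbitrarily small in $H^{\sigma+1}$. By B2, in the coordinates $z'$ the metric satisfies $\|g-\eta\|_{H^\sigma(B_{30})}\le\epsilon$ and the hypothesis of $(*)$. So $p\in O$, a contradiction.

The same applies to the past. Hence $O=M_\sigma$, and $M_\sigma$ is a development of class $H^s$. Zooming in on its $H^s$ charts and using $(*)$ once more gives point 2.

*Maximality.* Put $M=M_\sigma$, and let $M'$ be a development of class $H^r$ with $r>s_n$. Choose $\sigma'\in(s_n,\min(r,\sigma))$ with $\sigma'-\frac12\notin\mathbb Z$. Then $M'$ embeds in $M_{\sigma'}$. We have just seen that $M_{\sigma'}$ is of class $H^s$, so it embeds in $M_\sigma$. The composite embedding is unique by Proposition 2.2, and it has the stated regularity by Lemma B.1(i). This is point 1.

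Finally, if $M$ embeds in $M'$ compatibly with the initial embeddings, the composition $M\to M'\to M$ is the identity. So both maps are bijective. The remaining assertions of the theorem follow. ∎

## Appendix A. Causal curves and spacelike points of closed sets

Only the continuity of the metric is used here. We equip each development with a smooth structure compatible with its $C^1$ atlas, and measure lengths with a complete Riemannian metric. Both lemmas have time-reversed versions.

**Lemma A.1.** *In a development, $M\setminus S$ is the disjoint union of two open sets $M^\pm$, and future-directed causal curves cross $S$ from $M^-$ to $M^+$. Past-directed causal curves which start in a given compact set and stay in $M^+\cup S$ have uniformly bounded length.*

*Proof.* The flow of a complete smooth timelike vector field identifies $M$ with $\mathbb R\times S$, since each orbit meets $S$ once and transversally. As $S$ is spacelike, the first assertion follows.

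Suppose that the lengths are unbounded, and parametrise the curves by length. A sequence of them then converges locally uniformly to a curve defined on $[0,\infty)$. Such limits are causal for continuous metrics [5, Theorem 1.6]. The limit has no end point, because in a nearly Minkowskian chart $t$ decreases at a definite rate along all the curves.

The limit curve lies in the closed set $M^+\cup S$. But any inextendible extension of it meets $S$, and lies in $M^-$ to the past of that point. This is a contradiction. ∎

We use the following weak invariance theorem [7, Chapter 4, Theorem 2.4]. Let $Z\subset\mathbb R^N$ be closed, and let $\mathcal F$ be a bounded set-valued map with closed graph and non-empty convex values. Suppose that, whenever $q$ is a nearest point of $Z$ to some $y\notin Z$, there is $v\in\mathcal F(q)$ with $\langle y-q,v\rangle\le0$. Then each point of $Z$ is the initial point of a Lipschitz solution of $\dot c\in\mathcal F(c)$ which stays in $Z$.

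The theorem localises: outside a small open ball, enlarge $Z$ to everything and $\mathcal F$ to a large closed ball.

**Lemma A.2.** *Let $N$ be a development $M_1$, or a product $M_1\times M_2$ of two. Let $Z\neq\emptyset$ be closed in $N$ and contained in $M_1^+$, respectively in $M_1^+\times M_2^+$. Call a non-zero vector future if its component in each factor is future causal or zero. Then there are $q\in Z$ and a $C^1$ function $f$ near $q$ such that $f\ge f(q)$ on $Z$ near $q$, and $df(q)$ is positive on future vectors.*

*Proof.* Suppose not. In a nearly Minkowskian chart, or a product of two, let $\mathcal F(q)$ consist of the vectors $-v$, where $v$ is future and its time components add up to one. This map is bounded, has closed graph, and has convex values.

If $q$ is a nearest point of $Z$ to $y\notin Z$, our supposition applied to $f=|\cdot-y|^2$ gives the hypothesis of the invariance theorem. So every point of $Z$ is the initial point of a non-constant past-directed curve in $Z$.

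Take a maximal such curve, parametrised by length. By Lemma A.1, applied in each factor, its length is finite. It therefore has an end point in $Z$, from which it can be continued. This is a contradiction. ∎

## Appendix B. Manifolds of $H^{r+1}_{\rm loc}$ differentiability class

We work on $\mathbb R^k$, with $r>k/2$. The following facts are standard; see [10] for B2 and [14, Chapter 1] for B3.

**B1.** Multiplication is continuous from $H^a\times H^b$ to $H^c$ if $a+b\ge0$, $c\le\min(a,b)$ and $c<a+b-k/2$. Smooth functions vanishing at zero act continuously on $H^r$.

**B2.** If $X$ is small in $H^{r+1}$, then $\phi=\mathrm{id}+X$ is a $C^1$ diffeomorphism and $\|\phi^{-1}-\mathrm{id}\|_{H^{r+1}}\lesssim\|X\|_{H^{r+1}}$. For $0\le a\le r+1$, the map $(f,X)\mapsto f\circ\phi$ is continuous from $H^a\times H^{r+1}$ to $H^a$, and $\|f\circ\phi\|_{H^a}\lesssim\|f\|_{H^a}$. The corresponding local statements hold for all $H^{r+1}_{\rm loc}$ diffeomorphisms. By density, the Ricci tensor and the extrinsic curvature transform under them as usual.

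**B3.** The traces $\partial_t^jf|_{t=0}$, $0\le j<a-\frac12$, define a bounded map from $H^a$ to $\bigoplus_jH^{a-j-1/2}$, which has a bounded right inverse. If all these traces vanish and $a-\frac12\notin\mathbb Z$, then $\|\mathbf 1_{t>0}f\|_{H^a}\lesssim\|f\|_{H^a}$.

**B4.** On a fixed ball and for $0<\lambda\le1$, one has $\|f(\lambda\,\cdot)\|_{H^r}\lesssim\|f\|_{H^r(\mathbb R^k)}$. This follows from the scaling of the $L^\infty$ and $\dot H^r$ norms. By density, $f(\lambda\,\cdot)\to f(0)$ in $H^r_{\rm loc}$ as $\lambda\to0$. For $f\in H^{r-1}$, writing $f=f_0+\sum\partial_jf_j$ with $f_0,f_j\in H^r$ shows that $\lambda f(\lambda\,\cdot)\to0$ in $H^{r-1}_{\rm loc}$.

A local isometry $\psi$ from $g_1$ to $g_2$ satisfies the transformation law of the Christoffel symbols,
$$
\partial_a\partial_b\psi^\mu=\Gamma(g_1)^c_{ab}\,\partial_c\psi^\mu-\big(\Gamma(g_2)^\mu_{\nu\lambda}\circ\psi\big)\,\partial_a\psi^\nu\,\partial_b\psi^\lambda .\tag{B.1}
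$$

**Lemma B.1.** *Let $r>d/2$.*

*(i) A local isometry between $H^r_{\rm loc}$ metrics is of class $H^{r+1}_{\rm loc}$.*

*(ii) Let $\psi=\mathrm{id}+X$ be a local isometry from $g_1$ to $g_2$, defined near $\overline{B_1}$. If $\|g_a-\eta\|_{H^r(B_3)}\le\epsilon$ and $\|X\|_{C^1(B_1)}\le\epsilon$ with $\epsilon$ small, then $\|X\|_{H^{r+1}(B_1)}\lesssim\epsilon$.*

*Proof.* (i) If $\psi\in H^{\rho+1}_{\rm loc}$ with $\rho>d/2$, then by B1 and B2 the right-hand side of (B.1) lies in $H^{\min(\rho,r-1)}_{\rm loc}$. So $\psi\in H^{\min(\rho+2,r+1)}_{\rm loc}$, and we iterate.

(ii) For $0<\lambda\le1$ put
$$
X_\lambda=\lambda^{-1}\big(X(\lambda\,\cdot)-X(0)\big),\qquad N(\lambda)=\|X_\lambda\|_{H^{r+1}(B_1)} .
$$
The function $N$ is continuous. By B4 applied to $\partial X$, we have $N(\lambda)\lesssim\epsilon$ for small $\lambda$.

The map $\mathrm{id}+X_\lambda$ is a local isometry from $g_1(\lambda\,\cdot)$ to $g_2(X(0)+\lambda\,\cdot)$. By B4 these metrics are $O(\epsilon)$-close to $\eta$ in $H^r(B_2)$, uniformly in $\lambda$. As long as $N(\lambda)$ stays below a fixed small constant, (B.1), B1 and B2 give $\|\partial^2X_\lambda\|_{H^{r-1}(B_1)}\lesssim\epsilon$. Together with the $C^1$ bound, this gives $N(\lambda)\lesssim\epsilon$. By continuity, the bound holds up to $\lambda=1$. ∎
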